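\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\jac}{Jac}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\boB}{\mathcal{B}}
\newcommand{\boL}{\mathcal{L}}
\newcommand{\boN}{\mathcal{N}}
\newcommand{\boX}{\mathcal{X}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sE}{\mathsf{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}

\title{Quantum representations near a root of unity\\ and the Andersen--Masbaum--Ueno conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
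\maketitle

\begin{abstract}
We compute the exponential growth of the spectral radius of a mapping class in the SU(2) and SO(3) TQFTs when the root of unity defining the theory converges to another root of unity. The rate is an explicit multiple of the hyperbolic volume of the mapping torus. This proves the Andersen--Masbaum--Ueno conjecture for SU(2), for all surfaces and at all large levels, even or odd. The main tool is a quantization of the Chern--Simons line bundle which relates skein algebras of different levels.
\end{abstract}

\section{Introduction}

Let $\Sigma$ be a compact oriented surface of negative Euler characteristic. Its skein algebra $K(\Sigma,A)$ is spanned by banded links in $\Sigma\times[0,1]$ subject to the Kauffman relations. For $A=-1$ it is the ring of functions on the ${\rm SL}(2,\C)$ character variety \cite{PS}. At other roots of unity, this variety reappears in the centre \cite{BW,FKL1} and the algebra acts on the spaces of a TQFT.

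Write $A=e^{i\pi\tau/2}$, where $\tau=q/r$ is in lowest terms and $4\nmid q$. We denote by $\rho_\tau$ the projective representation of the mapping class group constructed in \cite{BHMV}, summed over all colourings of the boundary. It is the SU(2) theory of level $r-2$ if $q$ is odd and the SO(3) theory otherwise. Its operators are defined up to roots of unity, so they have a spectral radius.

March\'e \cite{Mar} considered sequences $\tau_n$ which approach a rational number at a distance of order $1/r_n$. He computed the limits of traces of curve operators, and interpreted the case $A^2\to-1$ by parallel transport along twist flows in the prequantum bundle. We use the same regimes, and the complexification of this parallel transport, to study mapping classes. Let $\vol(\phi)$ be the total volume of the hyperbolic pieces of the mapping torus of $\phi$.

\begin{thm*}
Let $s/t$ be a fraction in lowest terms with $t>0$, and let $\tau_n=q_n/r_n$ be such that $r_n\to\infty$ and $h=|q_nt-r_ns|$ is a constant at least $2$. For every mapping class $\phi$,
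$$\lim_{n\to\infty}\frac{2\pi th}{r_n}\log\big(\text{\rm spectral radius of }\rho_{\tau_n}(\phi)\big)=\vol(\phi).$$
\end{thm*}

The condition $h\geq2$ cannot be dropped, as $\rho_{1/r}$ is unitary. The theorem implies the SU(2) case of the conjecture of Andersen, Masbaum and Ueno \cite{AMU}.

\begin{cor*}
A mapping class has a pseudo-Anosov piece if and only if its image in the SU(2) quantum representation has infinite order at every sufficiently large level. The same holds for SO(3).
\end{cor*}

Indeed, the order is invariant under Galois conjugation, so we may take $q=r+2$, $r/2+1$ or $r/2+2$ according as $r$ is odd, $0$ mod $4$ or $2$ mod $4$, and $q=2$ for SO(3). Conversely, a class without pseudo-Anosov piece has a power which is a multitwist.

The conjecture was proved for the four-holed sphere in \cite{AMU}. Other families are treated in \cite{EJ,MS,DK}, and recently the derived subgroup of the Johnson kernel at prime levels in \cite{Det}. Detcherry and Kalfagianni \cite{DK} observed that at odd levels it would follow from the volume conjecture of Chen and Yang \cite{CY}. Our growth rate is the one suggested by Zagier's quantum modularity conjecture \cite{Zag}. Both conjectures concern traces rather than spectral radii, and we do not prove them. The article is organized as follows.

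\begin{itemize}
\item[-] Section 2 shows the main idea on the torus.
\item[-] Sections 3 and 4 construct a homomorphism between skein algebras of different levels. It is a higher genus form of Rieffel's bimodules \cite{Rie}. The construction uses difference operators as in \cite{DS} and residue conditions in the spirit of \cite{GKV}.
\item[-] Section 5 interprets the resulting holonomy as a hyperbolic volume and bounds it with the natural maps of \cite{BCG}.
\item[-] Section 6 estimates norms. The lower bound comes from Virasoro minimal models, through the method of \cite{EKMZ} and the comparison theorem of \cite{DW}.
\item[-] Section 7 converts a large norm into a large trace, hence a large eigenvalue.
\end{itemize}

\section{The torus case}

This section is only a guide. For $\tau=1/N$, the skein algebra of the torus acts on functions of $y$ through integer shifts and multiplication by $e^{\pm i\pi y/N}$. Consider the operator from level $N$ to level $N'=N+D$ with matrix
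$$G(y',y)=\exp\big(-N^2(y'/N'-y/N)^2\big).$$
It is invariant under $(y',y)\mapsto(y'+N',y+N)$. Its product with a similar operator in the opposite direction is therefore a rapidly convergent difference operator with periodic coefficients. As $N\to\infty$, the symbol of $G$ tends to a theta function, which is a section of a line bundle with connection on $(\C^*)^2$. Moving $G$ across an operator $e^{Nua}$ replaces $N$ by $N'$, at the cost of the holonomy along the Hamiltonian flow of $a$. Thus growth in $N$ is measured by a holonomy.

\section{The skein algebra near a root of unity}

\subsection{Conventions}

By passing to the double, we assume that $\Sigma$ is closed of genus $g\ge2$, and put $d=3g-3$. After tensoring with representations of finite image, the theories with parameters $A$ and $iA$ become isomorphic. For odd $r$ this is the tensor product formula of \cite{BHMV}. For even $r$, the category for $iA$ is a modular subcategory, hence a factor \cite{Mu}, of the product of the category for $A$ by the semion category. Using also complex conjugation, we may assume that $s$ is odd and
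$$\tau=\tau_0+\frac1{t^2N},\qquad \tau_0=\frac st,\qquad N=\frac r{th}.$$
We write $K_N,V_N,\rho_N$ for the algebra, the TQFT space and the representation, and $K_\infty$ for the algebra at $\tau_0$. Constants never depend on $N$.

We norm $V_N$ by declaring a basis of spin networks orthonormal. The products $\prod_{n\le k}2\sin\pi n\tau$ with $k<r$ have modulus $e^{O(N)}$. By the fusion formulas \cite{MV}, a change of pants decomposition, the invariant Hermitian form and their inverses thus have norm $e^{O(N)}$. In particular $\|\rho_N(\psi^{-1})\|=e^{O(N)}\|\rho_N(\psi)\|$, uniformly in the mapping class $\psi$.

Let $\boX$ be the variety of ${\rm PSL}(2,\C)$ characters which lift to ${\rm SL}(2,\C)$. A multicurve is \emph{even} if it is null-homologous mod 2. Threading each component by the Chebyshev polynomial $T_t$ identifies the centre of $K_\infty$ with the even part of the skein algebra at a fourth root of unity \cite{BW,FKL1}. By \cite{PS,Mar} this is $\C[\boX]$, a multicurve giving the product of its traces up to sign.

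A \emph{central letter} is a threaded even multicurve minus a constant. For such an $a$, the derivation $N[a,\cdot]$ has a limit. On $\C[\boX]$ the limit is a vector field $\xi_a$ with $\omega(\xi_a,\cdot)=-da$, where $\omega$ is a multiple of Goldman's symplectic form \cite{FKL2}. To fix the multiple, write $M=e^{i\pi\theta}$ for the eigenvalue of a curve and $L$ for the eigenvalue of a twist along it. A threaded strand crossing the curve shifts $\theta$ by $\pm1/N$ modulo integers. Hence the flow of a function $a(\theta)$ is the twist $L=e^{u\,\partial a/\partial\theta}$.

\subsection{Words and norms}

Remove a disc from $\Sigma$ and filter the skein algebra by the intersection number with an ideal triangulation. Leading terms multiply, up to powers of $A$, as in the finitely generated monoid of normal coordinates \cite{FKL1}. So there are central letters $a_1,\dots,a_l$ and a finite set $\boB$ of multicurves such that the \emph{ordered monomials} $a_1^{k_1}\cdots a_l^{k_l}\beta$, $\beta\in\boB$, span each filtered piece. We have two rewriting rules:
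\begin{itemize}
\item[-] $ba_i=A^na_ib+N^{-1}(\text{terms of lower degree})$ for each letter $b$;
\item[-] $\beta\beta'$ is a combination of ordered monomials of no greater degree.
\end{itemize}
All coefficients are bounded. The same holds for a subsurface. The \emph{order} of a word in these letters is its number of central letters.

\begin{lem}\label{words}
Let $w$ be a word of length $\ell$ and order $k$. In each case below, $w$ is a combination $\sum c_{w'}w'$ of ordered monomials of length $O(\ell)$ with the stated bound.
\begin{enumerate}
\item If $\ell=O(N)$, then $\sum|c_{w'}|\le e^{O(N)}$.
\item If $C\ell/N\le\delta^2\le1$, then $\sum|c_{w'}|\delta^{{\rm order}(w')}\le C^\ell\delta^k$.
\end{enumerate}
\end{lem}
\begin{proof}
Give a word with $I$ inversions and $n$ letters from $\boB$ the weight $(1+1/\ell)^IB^n$, multiplied by $B'^{\,\rm degree}$ in the first case and by $\delta^{\rm order}$ in the second. Rewriting never increases the degree and creates $O(\ell)$ inversions. The second rule halves the total weight if $B$ is large. The first multiplies it by at most $(1+1/\ell)^{-1}+\epsilon$, where $\epsilon=O(B/NB')$ or $O(B/N\delta^2)$. This is less than 1 for suitable constants, so iterated rewriting converges.
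\end{proof}

Let $B_N$ be the quotient of $K_N$ by the relations $T_r(\gamma)^2=4$, for all simple curves $\gamma$. It is finite dimensional and acts on $V_N$. Let $\|b\|_R$ be the infimum of $\sum|c_w|R^{{\rm length}(w)}$ over the expressions $b=\sum c_ww$ in $B_N$.

\begin{lem}\label{norms}
\begin{enumerate}
\item For a large enough constant $R_0$, the norm $\|\cdot\|_{R_0}$ is computed by words of length $O(N)$, and it bounds the operator norm on $V_N$ up to $e^{O(N)}$.
\item There is a finite list of curves $\gamma_j$ such that each matrix unit of $V_N$ is an integral, with total mass $e^{O(N)}$, of products $\prod_j\gamma_j^{i_j}e^{Nu_jT_t(\gamma_j)^2}$ with $i_j<2t$ and $|u_j|=1$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma \ref{words} and the relations of $B_N$, there is $C$ such that a word of length at most $(C+1)N$ is a combination of words of length at most $CN$, with total coefficient $e^{O(N)}$. This gives the first claim. Curves are diagonal in suitable spin network bases, so ordered monomials of length $O(N)$ have operator norm $e^{O(N)}$.

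Realize generators of the monoid of colourings by multicurves. A product of their powers sends the empty link to a unit times the corresponding spin network, plus smaller colourings. The projectors on basis vectors are Lagrange polynomials in the pants curves. Using adjoints, we write each matrix unit as a combination, with coefficients $e^{O(N)}$, of products of $O(N)$-th powers of a fixed list of curves. Cauchy's formula concludes.
\end{proof}

\subsection{Convergent families}

Complete $K_\infty$ for all its word norms. It is finite over its centre, so the centre of the completion is the ring of holomorphic functions on $\boX$. A family $b_N\in B_N$ \emph{converges to} $b$ if, for all $R$ and $\epsilon$, some fixed polynomial in the letters is $\epsilon$-close for $\|\cdot\|_R$ to $b$ and to all but finitely many $b_N$. Convergence is compatible with products, entire series, inverses and linear differential equations.

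Let $x_e$ be the curves of a pants decomposition. Multiplying by $x_e$ a multicurve which meets it $n>0$ times gives its two fractional twists, with coefficients $A^{\pm n}$, plus multicurves with fewer intersections. So the skein algebra is a free right $\Z[A^{\pm1}][x]$-module. A basis $b_\mu$ consists of the multicurves with Dehn--Thurston twists 0 or 1 and no component $x_e$.

\begin{lem}\label{egorov}
If $a$ is a central letter, conjugation by $e^{Nua}$ preserves convergent families, locally uniformly in $u\in\C$. It acts on central limits by the flow of $\xi_a$.
\end{lem}
\begin{proof}
Choose the pants decomposition so that $a\in\C[x]$. Bounding the intersection numbers defines a free module of finite rank containing all letters. On it, $N[a,\cdot]$ is a convergent matrix of polynomials in $x$. Exponentiating proves the claim for letters, and it extends by multiplicativity.
\end{proof}

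\section{Changing the level}

\begin{thm}\label{level}
There are an integer $D>0$ and, for large $N$, non-unital homomorphisms $\iota$ from $B_N$ to matrices of a fixed size over $B_{N+D}$, such that:
\begin{enumerate}
\item $P=\iota(1)$ converges to an idempotent of rank one with central entries, whose image is a line bundle $\boL$ on $\boX$.
\item For every multicurve $b$, the family $N(\iota(b)-bP)$ has a limit $\Theta(b)$.
\item If $a$ is a central letter, $\Theta(a)$ has central entries. On the smooth locus, $\nabla_{\xi_a}=\xi_a+\Theta(a)$ defines a holomorphic connection on $\boL$ with curvature $D\omega$.
\end{enumerate}
\end{thm}

Since $P\iota(b)=\iota(b)$, the image of a word $b_1\cdots b_\ell$ is $\prod(b_i+O(1/N))P$. Hence $\iota$ sends a family converging to $b$ to one converging to $bP$. By Lemma \ref{norms},
\begin{equation}\label{bounded}
\|\iota(b)\|_{R_0}\le C\|b\|_{R_0}.
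\end{equation}

\subsection{Difference operators}

Take the pants decomposition given by the planar ladder graph with $g$ bounded faces. Its pants curves and face curves contain Lickorish's system, so they generate $K(\Sigma,A)$ when $A^4\ne1$ \cite{San}. Let $\Lambda\subset\Z^d$ be the lattice of vectors with even sum at each vertex.

On spin networks with large colours $c_e$, a skein element acts by a difference operator in $z_e=\tau(c_e+1)$. Its coefficients are rational in $A$ and the $e^{i\pi z_e/2}$. For any complex $\tau$ and generic $z$ we thus get a module $\boN_z$, with basis $e_{z+\tau j}$ indexed by $j\in\Lambda$. We write $Be_z=\sum_jB_j(z)e_{z+\tau j}$.

To each vertex attach the four forms $p=\frac12(\pm z_1\pm z_2\pm z_3)$ with an odd number of minus signs. Put $\{u\}=2\sin\pi u$ and $\{n\}!=\prod_{k\le n}\{k\tau\}$. Multiply each spin network by $\prod_e\{c_e\}!/\prod_v\{1+\frac12(c_1+c_2+c_3)\}!$. The formulas of \cite{MV} then give $x_e=-2\cos\pi z_e$ and, for a face curve $\gamma$,
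\begin{equation}\label{face}
\gamma\,e_z=\sum_{\epsilon}\frac{\prod_{v\in\gamma}\{\frac12(\epsilon_1z_1+\epsilon_2z_2+\epsilon_1\epsilon_2z_3+\tau)\}}{\prod_{e\in\gamma}\{\epsilon_ez_e\}}\;e_{z+\tau\epsilon}.
\end{equation}
Here $\epsilon$ assigns signs to the edges of the face, and $1,2$ are its two edges at $v$. At $v$ exactly one form $p^-$ decreases and one form $p^+$ increases, and the numerator is $\{\tau/2-p^-\}$. Twisting $\gamma$ about $x_e$ multiplies the coefficient by $-Ae^{i\pi\epsilon_ez_e}$.

The \emph{edge walls} are $z_e\in\Z+\tau\Z$ and the \emph{vertex walls} are $p(z)\in\Z+\tau(\frac12+\Z)$. When $\im\tau>0$ they are locally finite. A point of a vertex wall is then called \emph{above} or \emph{below} according to the sign of the coefficient of $\tau$.

\begin{lem}\label{coef}
There are unique functions $c_{\mu j}$, meromorphic in $(\tau,z)$, such that $e_{z+\tau j}=\sum_\mu c_{\mu j}(z)\,b_\mu e_z$. Only multicurves with $O(|j|)$ intersections occur. There is an integer $n_0\ge2$ such that, for bounded $\tau$ and $z$,
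$$|c_{\mu j}(z)|\le e^{O(1+|j|^{n_0})}\epsilon^{-O(|j|)},$$
where $\epsilon\le1$ is a lower bound for the distance from $z$ to the walls whose coefficient of $\tau$ is $O(|j|)$. The word norms and the difference coefficients of these $b_\mu$ obey the same bound.
\end{lem}
\begin{proof}
Combinations of the twists of a face isolate each term of \eqref{face}, and the vectors $\epsilon$ generate $\Lambda$. So $e_{z+\tau j}$ is a combination of words of length $O(|j|)$ applied to $e_z$, with $O(|j|)$ wall factors in the denominators. Thus $K/K(x-x(z))$ maps onto $\boN_z$. By the rule for multiplying by $x_e$, the eigenvalues of $x$ on the source are the $x(z+\tau j)$, each once. The map is therefore generically an isomorphism.

Resolving crossings and using the filtration, we write a multicurve of size $k$ as a polynomial in the letters of degree $O(k)$ and height $\exp k^{O(1)}$. This bounds $b_\mu$. The coefficients in $\Z[A^{\pm1}][x]$ of a word of length $k$ solve a linear system whose size and degrees are $k^{O(1)}$ and whose heights are $\exp k^{O(1)}$. Cramer's rule and Gelfond's inequality bound them in the same way.
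\end{proof}

If $B=\sum b_\mu f_\mu(x)$, then
\begin{equation}\label{fmu}
f_\mu=\sum_jc_{\mu j}B_j.
\end{equation}
For real $\tau$, consider the norms $\sum_je^{C|j|^{n_0}}\sup_{\im z=\eta}|B_j|$, for all $C$ and all $\eta$ with $\eta_e\neq0$ and $p(\eta)\ne0$. By \eqref{fmu} and Cauchy's inequalities, each word norm is bounded by one of them, uniformly in $N$. So the closure $\bar K_N$ of $K_N$ for these norms maps homomorphically to $B_N$, and families converging for these norms give convergent families.

Suppose now that $\im\tau>0$. For an edge $e$ with ends $v,v'$, put
$$\Phi_\tau(u)=\prod_{n\ge0}\big(1-e^{2i\pi(u+(n+\frac12)\tau)}\big),\qquad
\Gamma_v=\frac{e^{-i\pi(z_1^2+z_2^2+z_3^2)/2\tau}}{\prod_p\Phi_\tau(p)},\qquad\Gamma_e=\Gamma_v\Gamma_{v'}.$$
A face step multiplies $\Gamma_v$ by $\{p^++\tau/2\}/\{p^--\tau/2\}$. Let $\sigma$ be the reflection $z_e\mapsto2n-z_e$, and let $f,f'$ be the neighbours of $e$ along one of its faces. Every skein element satisfies
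\begin{equation}\label{sym}
B_{\sigma j}(\sigma z)=(-1)^{(n+1)(j_f+j_{f'})}\,\frac{\Gamma_e(z+\tau j)}{\Gamma_e(z)}\,B_j(z),
\end{equation}
as one checks on \eqref{face}. On the mirror $z_e=n$, the forms at $v$ pair up with sums $\pm n$, and the factor in \eqref{sym} equals 1 when $j_e=0$. For $z$ on the mirror, this factor thus defines an involution of $\boN_z$ which covers $\sigma$ and fixes the basis vectors on the mirror.

\begin{lem}\label{lattice}
Let $z$ be a very general point of a wall with local equation $\varpi$. Over the holomorphic germs at $z$, the vectors $b_\mu e_z$ form a basis of the following module.
\begin{enumerate}
\item On a vertex wall: all holomorphic vectors if $z$ is below. If $z$ is above, those whose coefficients below are divisible by $\varpi$.
\item On an edge wall: the vectors with at most a simple pole, whose residue is odd for the involution.
\end{enumerate}
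In genus 2 each form occurs at two vertices, and $\varpi$ is replaced by $\varpi^2$ in the first case.
\end{lem}
\begin{proof}
On a vertex wall the $x_e$ separate the points of $z+\tau\Lambda$. All coefficients of \eqref{face} are units, except those of the steps from above to below. By reordering its steps, a path avoids these unless it goes from above to below, and then it uses only one.

On an edge wall the $x_e$ separate points up to reflection. The coefficients are units, except for steps leaving the mirror, which have simple poles with odd residue by \eqref{sym}. So the stated module is stable. Starting from $e_z$ we reach the mirror, and one more step gives a polar vector supported on a pair of symmetric points. Multiplying it by $x_e$ minus one of its two values gives either basis vector of the pair. Paths avoiding the mirror carry these vectors to all other pairs.
\end{proof}

\subsection{Kernels}

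Let $D$ be sufficiently divisible, $N'=N+D$, $\kappa=N'/N$ and $c=Dt^2$. The parameters $\tau$ and $\tau'$ are related by an element of ${\rm SL}(2,\Z)$ which is trivial mod $D$:
$$1/\kappa=1+Dst-c\tau',\qquad \tau/\kappa=(1-Dst)\tau'+Ds^2.$$
We consider operators $Ge_z=\sum_jG_j(z)e'_{z'}$ with $z'=z/\kappa+\tau'j$, positions being read mod $4\Z^d$. A shift by $\epsilon$ of the source thus shifts the index of the target by $(1-Dst)\epsilon$, and walls go to walls. The role of $\Gamma'_v(z')/\Gamma_v(z)$ is played by
$$\Xi_v(z,j)=\exp\Big(-\frac{i\pi}2\sum_{e\ni v}\Big(\tau'j_e^2+\frac{2j_ez_e-cz_e^2}\kappa\Big)\Big)\prod_p\frac{\Phi_\tau(p(z))}{\Phi_{\tau'}(p(z'))}.$$
Substitution shows that it transforms like this quotient under shifts of the source and of the target. For even $j$ it is invariant under the translations $(z,j)\mapsto(z+v,j+cv)$, $v\in\Lambda$.

The last factor is a product of Shintani--Faddeev cocycles \cite{Dim,Kop}. It continues meromorphically to a full neighbourhood of $\tau_0$, keeps the zeros and poles visible in the product, and has finite order at most 2 in $z$. The factor of a form $p$ has poles where $z$ is above and $z'$ below, and zeros in the opposite case.

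The product of $\Xi_v$ with its image under $(z_e,j_e)\mapsto-(z_e,j_e)$ is elliptic without zeros or poles. We normalize $\Xi_v$ by a constant so that this product is 1. On a mirror $(z_e,j_e)=(n,cn)$ with $j$ even, $\Xi_v$ is then a constant sign, the same at both ends of $e$. So $\Xi_e=\Xi_v\Xi_{v'}$ equals 1 there.

\begin{defn}
A kernel is a family $G_j(z)$, $j\in4t\Z^d$, entire in $z$ and holomorphic in $\tau$ near $\tau_0$, such that:
\begin{enumerate}
\item $G_j(z)=O\big(\exp(-\epsilon|j-c\re z|^{2n_0}+|\im z|^{2n_0}/\epsilon)\big)$, for a fixed small $\epsilon$;
\item $G_j(z)$ is divisible by $\varpi$, as in Lemma \ref{lattice}, when $z$ is above and $z'$ below;
\item $G_{\sigma j}(\sigma z)=\Xi_e(z,j)G_j(z)$ for the reflection $\sigma:z_e\mapsto-z_e$;
\item $G$ is invariant under translations by $\Lambda$, and by $\frac1t\Lambda$ when $\tau=\tau_0$.
\end{enumerate}
\end{defn}

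Kernels form a Banach space. By the last condition they commute with the skein algebra at $\tau_0$. Kernels $H$ from $N'$ to $N$ are defined in the same way, with $-D$ and $\Xi^{-1}$.

\begin{lem}\label{member}
For kernels $G,H$ and $b\in K_N$, the operator $GbH$ lies in $\bar K_{N'}$, and $b\mapsto GbH$ induces a map $B_N\to B_{N'}$. The same holds with the levels exchanged.
\end{lem}
\begin{proof}
Define $f_\mu$ by \eqref{fmu} for $B=GbH$, and suppose first that $\im\tau>0$ is small. By Lemma \ref{lattice} the terms have poles of bounded order. The series therefore converges to a meromorphic function, by Lemma \ref{coef} and the maximum principle on small discs whose boundary avoids the walls. The second and third conditions on kernels say that $G$ and $H$ preserve the modules of Lemma \ref{lattice}. Hence $f_\mu$ has no pole in codimension one and is entire. As $B$ satisfies \eqref{sym}, $f_\mu$ is invariant under all the reflections, so it is an entire function of $x$.

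Let $\tau$ tend to a real value. Near any of our tori $\im z=\eta$, choose one at distance comparable to $\im\tau$ or more from all walls. The term $j$ meets a nearby wall only if $|j|\im\tau$ is bounded below. So the bounds are uniform and the conclusion passes to the limit. The series $\sum b_\mu f_\mu(x)$ then converges to $B$.

It remains to prove $T_{r'}(\gamma)G=G\,T_r(\gamma)$ for all curves. For pants curves this follows from $r'=\kappa r$. For a face, possibly twisted, $T_r(\gamma)$ commutes with the $x_e$ up to sign, so it involves only the shifts $r\epsilon$. Its coefficients are products of those of \eqref{face} over a full period. These are functions of $rz$ which depend only on $(q,r)$ mod 8, and the identity follows from the invariance of $G$ under translation by $q\epsilon$.

Now threading by $T_r$ is a homomorphism from $K(\Sigma,A^{r^2})$ \cite{BW}. By the proof of Lemma \ref{coef}, any element of this algebra, multiplied by a suitable nonzero polynomial in $x$, is generated by pants curves and twisted faces. That polynomial acts by a nonzero function and can be cancelled.
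\end{proof}

At $\tau_0$, the operator $HG$ is central, so it is a holomorphic function on $\boX$.

\begin{lem}\label{generate}
There are finitely many pairs of kernels such that the functions $H_iG_i$ have no common zero on $\boX$.
\end{lem}
\begin{proof}
By Baire's theorem and induction on the dimension of the common zero set, it suffices to treat one point of $\boX$. In a simple $K_\infty$-module over this point, take an eigenvector of the $x_e$, with eigenvalue $x(z_*)$. Consider the hyperplanes on which some $z_e$ or some $p$ lies in $\frac1{2t}\Z$. They have finitely many flats up to translation. For $D$ sufficiently divisible, the smallest flat through $z_*$ thus contains a point $z_0$ with $j_0=cz_0\in4t\Z^d$.

For the index $j_0$, the second condition on kernels asks for $\max(0,cu-p(j_0))$ zeros or fewer near each hyperplane $p(z)=u\in\frac1{2t}\Z$. In particular it asks for none near $z_*$. The same holds for the translates of this condition by $\frac1t\Lambda$. Let $f$ be $\exp(-\sum z_e^{2n_0})$ times the canonical products of genus 2 with all these zeros. Put $f$ in index $j_0$, and sum over translations by $\frac1t\Lambda$ and then over reflections, with the factors $\Xi$. Given the divisor of $\Xi$, the result is a kernel $G$. We construct $H$ similarly from $-j_0$.

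The stabilizer of $z_*$ fixes $j_0$ and acts on the value at $(z_*,j_0)$ by signs. The factors $\Xi$ are multiplicative in $D$, so these signs become trivial on doubling $D$. Multiply $f$ by a high power of a polynomial times a Gaussian, chosen to equal 1 at $z_*$ and to be small near the rest of its orbit. On a small disc through $z_*$ whose boundary avoids the walls, $HG$ is then a diagonal operator, with a fixed nonzero value at $z_*$, plus an arbitrarily small error. By \eqref{fmu} and the maximum principle, $HG$ does not kill our eigenvector.
\end{proof}

\subsection{Proof of Theorem \ref{level}}

By Cartan's Theorem B there are holomorphic functions with $\sum h_iH_iG_i=1$ on $\boX$. Let $G$ range over the $G_i$ and finitely many operators $N(G_ib-bG_i)$, which have limits at $\tau_0$, and let $H$ range over the $H_i$. We claim that for each $R$ there is $R'$ such that the maps $b\mapsto GbH$ are bounded from $\|\cdot\|_{R'}$ to $\|\cdot\|_R$, uniformly in $N$.

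Choose polynomials $p_i$ close to the $h_i$ and put $v=1-\sum p_iH_iG_i$. For a letter $b$ and a word $w$,
$$GbwH=\sum_i(Gbp_iH_i)(G_iwH)+GbvwH.$$
The family $Gbp_iH_i$ converges to $(GH_i)bp_i$, whose $R$-norm has a bound independent of $R'$. So the largest norm $\mathcal M$ of our maps, which is finite, satisfies $\mathcal M\le\max\big(C,(C/R'+\|v\|_{R'})\mathcal M\big)$ for large $N$. Choosing $R'$ and then the $p_i$ proves the claim.

These maps therefore preserve convergent families. Lift the $h_i$ to convergent families and correct them by the inverse of a family tending to 1, so that $\sum h_iH_iG_i=1$ in $B_N$. Then $\iota(b)=(G_i\,b\,h_jH_j)_{i,j}$ is a homomorphism with the first two properties.

At $\tau_0$, view a central operator as a function of $\theta=tz$ and $L$, the shift $j$ being $L^{j/t}$. These are local coordinates on a dense open subset of $\boX$. Modulo periods and to first order, the component $j$ of a central letter $a$ moves $\theta$ by $j/tN$, and the component $j$ of $G$ moves it by $(j/t-D\theta)/N$. Hence $\omega=d\theta\wedge d\log L$ and
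$$N(Ga-aG)\longrightarrow-\xi_aG+D\,(\theta\cdot d\log L)(\xi_a)\,G.$$
So the column $(G_i)$ is a local section of $\boL$ in which $\nabla$ has connection form $D\,\theta\cdot d\log L$. The connection extends to the smooth locus, because the $\Theta(a)$ are holomorphic and the $\xi_a$ span its tangent spaces.\qed

\section{A geometric interpretation}

\subsection{The volume of a chain}

A section $f$ of a flat $\Hy^3$-bundle over $\Sigma$ splits the connection as $\alpha+i\,df$, where $\alpha$ is an SO(3) connection. On the space of pairs (flat bundle, section), put $\lambda=\frac12\int_\Sigma\langle df\wedge\delta\alpha\rangle$. The following facts are read off from this formula.
\begin{itemize}
\item[-] $d\lambda$ is a multiple of the imaginary part of Goldman's form.
\item[-] If the bundle is fixed, $\int\lambda$ is the volume swept by $f$.
\item[-] If $f$ maps an annulus into the axis of its holonomy and we twist there, $\int\lambda$ is half the length times the angle, up to sign.
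\end{itemize}
The last fact determines the multiple in the first. We orient $\Hy^3$ so that $d\lambda=-2\pi\re\omega$. Then $\lambda=-2\log|M|\,d\arg L$ along such a twist.

A section is \emph{simplicial} if it is straight on a fixed triangulation. Two simplicial sections of a bundle are joined by a homotopy of bounded volume, since tetrahedra have bounded volume. A \emph{chain} is a sequence of moves applied to a flat bundle, each being a mapping class or the flow of a central letter during a complex time. Its \emph{volume} is $\int\lambda$ along a path of sections which starts and ends with simplicial ones. It is well defined and additive up to $O(1)$.

\begin{lem}\label{holonomy}
Suppose that a chain of flows has its ends in a fixed compact subset of $\boX$. Then the parallel transport in $\boL$ from its end to its origin has norm $\exp(-\frac D{2\pi}{\rm volume}+O(1))$.
\end{lem}
\begin{proof}
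The logarithm of the norm is the integral of a real 1-form $\varkappa$ with $d\varkappa=D\re\omega$. Choose the simplicial section smoothly in the representation. Then $\varkappa+\frac D{2\pi}\lambda$ is closed on the space of irreducible representations. It is exact because this space has first Betti number zero: its quotient contains the cotangent bundle of the moduli space of stable bundles as a dense Zariski open set \cite{Hit}.

The character variety has rational singularities \cite{BS}, so holomorphic 1-forms on its smooth locus extend to a resolution \cite{KS}. Hence the primitive extends to a resolution of the representation variety and is bounded on compact sets. It varies boundedly under conjugation. Reducible chains are covered by continuity.
\end{proof}

A \emph{slot} is a finite list of central letters $a_j$ in which each multicurve is followed by the doubles of its components, unless it is itself a doubled curve. It defines the operators $E(u)=\prod_je^{Nu_ja_j}$ and the corresponding chain of flows. A passage through the slot is \emph{$\sK$-critical} if $a_j=2\sK\bar u_j$ along the $j$-th flow. The \emph{action} of a chain is its volume plus $2\pi\sK\sum|u_j|^2$ for each slot.

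\begin{lem}\label{slot}
The action of a $\sK$-critical passage is bounded above, uniformly in $\sK\ge1$.
\end{lem}
\begin{proof}
Let $a=b-b_0$ be a letter whose multicurve $b$ has components with eigenvalues $|M_i|\ge1$. Placing these on their axes, we find that the action of its flow is
$$2\pi\sK|u|^2-2\pi\sum_i\log|M_i|\,\re\Big(ub\,\frac{M_i-M_i^{-1}}{M_i+M_i^{-1}}\Big)+O(1).$$
Substitute $u=\bar a/2\sK$. Apart from the last term, we get at most $-|b|^2\sum\log|M_i|/\sK$ if $|b|$ is large, and at most $C(1+\sum\log|M_i|)/\sK$ otherwise. In the second case, a large $M_i$ is compensated by the double of that component.
\end{proof}

\subsection{Natural maps}

Let ${\rm v}(\psi)$ be the supremum over $\boX$ of the absolute value of the volume of a mapping class $\psi$. Let $V_R(X,Y)$ be the renormalized volume of the quasi-Fuchsian manifold with ends $X,Y$. It differs by $O(1)$ from the volume of the convex core \cite{Sch}.

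Suppose also that $\phi$ is pseudo-Anosov on a connected subsurface $S$, possibly $\Sigma$ itself, with mapping torus of volume $V$. For chains supported in $S$ we keep the section fixed outside $S$, and push each boundary curve to a fixed point at infinity of its holonomy. Up to $O(1)$, the volume of such a chain then depends only on the characters of $S$ with these fixed points. Let $x_\phi$ be the character of $S$ in the hyperbolic mapping torus, oriented so that the volume of $\phi$ at $x_\phi$ is $+V$. Near $x_\phi$ we choose the sections smoothly.

\begin{lem}\label{natural}
\begin{enumerate}
\item For fixed $X$, one has ${\rm v}(\psi)\le V_R(X,\psi X)+O(1)$.
\item An orbit segment of $\phi$ of length $n$ has volume at most $nV+C$ in absolute value. For each neighbourhood $U$ of $x_\phi$ there is $\eta>0$ such that the volume is at most $nV+C-\eta k$, where $k$ is the number of points outside $U$.
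\item For each neighbourhood $U_1$ there are $U_0$ and $\eta_0>0$ such that an orbit segment from $U_0$ to $U_0$ which leaves $U_1$ has volume at most $nV-\eta_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We recall the construction of \cite{BCG}; see \cite{FKl} for arbitrary representations. Given a family of points of $\Hy^3$ and a unit vector $w\in\ell^2$, take the barycentre of their visual measures with weights $w_i^2$. Let $Q$ be the mean of $dB\otimes dB$ at the barycentre, $B$ being the Busemann function. The barycentre map has 3-dimensional Jacobian at most $8\sqrt{\det Q}/\det(1-Q)\le3\sqrt3$, and near equality forces $Q$ to be near $1/3$.

Take an orbit $(o_i)$ of a Kleinian group containing the surface group, and assign target points to it equivariantly. For $\varsigma>2$, the weights proportional to $e^{-\varsigma\,d(\cdot,o_i)}$ give an equivariant map $F:\Hy^3\to\Hy^3$ with $|\jac F|\le(\varsigma/2)^3$.

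A simplicial section is barycentric up to reparametrization, so interpolating the weights joins it to the restriction of $F$ to any uniformly Lipschitz surface, with bounded volume. If $S$ has boundary we may assume by continuity that the boundary holonomy is loxodromic. We put the boundary on its axis and extend the section over the cusp by spreading the weight along the axis. The weights are then Lipschitz for the finite area metric, so the deep parts of the cusps contribute arbitrarily little. Thus volumes equal $\int\jac F$ up to two bounded boundary terms. Let $\varsigma\to2$. Applying this to the convex core gives the first claim, and applying it to $n$ fundamental domains of the cyclic cover gives the bound $nV+C$.

Suppose that along a sequence $\varsigma\to2$ and $\jac F\to1$ locally in measure. Where $Q\le2/3$, both $dF$ and the derivative of $Q$ are bounded. Hence $Q\to1/3$ locally uniformly and $|dF|^2\le3+o(1)$. After conjugation, a subsequence converges to a map with $dF\in{\rm SO}(3)$, which is an isometry. So if the deficit $\int((\varsigma/2)^3-\jac F)$ is small on a long window around some time, the orbit is near $x_\phi$ at that time and $F$ is near an isometry. This gives the second claim.

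For the third, extend the segment by many steps at both ends. If $U_0$ is small, this changes its volume by almost exactly $V$ per step. Each extension then has bounded deficit, so it contains a long window with small deficit. At the centres of these two windows, the representations are close and have conjugate boundary holonomies, and the maps $F$ are close on large compact sets. The two boundary terms therefore almost cancel. Between the windows, leaving $U_1$ costs a definite deficit.
\end{proof}

\subsection{Critical chains}

\begin{prop}\label{chains}
Consider a slot supported in $S$ whose letters vanish at $x_\phi$. For $m$ and $\sK$ large enough, every chain which alternates $n$ times $\phi^m$ and a $\sK$-critical passage has action at most $nmV+C$, with $C$ independent of $n$.
\end{prop}
\begin{proof}
The point $x_\phi$ is a hyperbolic fixed point of $\phi$ on its symplectic leaf \cite{McM,Kap}. Nearby leaves are indexed by the logarithms $\mu$ of the boundary eigenvalues. Each has a fixed point $x(\mu)$, of volume at most $V-\epsilon|\mu|^2$ \cite{NZ}. Add the differential of a smooth function to $\lambda$, so that it vanishes at $x(\mu)$. The volume of one step is then critical there. Add next the differential of a quadratic Lyapunov function. On a neighbourhood of $x_\phi$, a step now has volume at most $V-\epsilon|x|^2$, where $|x|$ is the distance to $x_\phi$. A critical passage has $|u|=O(|x|/\sK)$ and action $O(|x|^2/\sK)$. For large $\sK$, a piece of chain in this neighbourhood thus has action at most $V$ per step.

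Take a relatively compact $U_1$ in this neighbourhood, and a small $U_0$ as in Lemma \ref{natural}. Cut the chain whenever it visits a smaller neighbourhood $U_0'$. We claim that the pieces between visits which leave the first neighbourhood also have action at most $V$ per step.

Consider a piece of length $k$. By Lemmas \ref{slot} and \ref{natural}, its action is at most $kV+C(1+k/m)-\eta k$. This suffices if $k$ and $m$ exceed some $k_0$. A shorter piece contains at most one slot and stays in a compact set. As $\sK\to\infty$ it approaches a true orbit, and the third part of Lemma \ref{natural} applies. The two extreme pieces account for the constant.
\end{proof}

\section{Norms}

\subsection{The upper bound}

Let $\psi_1\cdots\psi_n=1$ be mapping classes and let $E_1,\dots,E_n$ be slots with constants $\sK_j\ge1$. Put
$$F_N(u)=\prod_j\rho_N(\psi_j)E_j(u_j),\qquad \mathcal Q(u)=\sum_j\sK_j|u_j|^2.$$

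\begin{prop}\label{upper}
Let $\mathcal A$ be the supremum of the actions of the corresponding critical chains. There is $C$, independent of all these data, such that
$$\limsup_{N\to\infty}\frac1N\log\sup_u\|F_N(u)\|e^{-N\mathcal Q(u)}\le\frac{\mathcal A}{2\pi}+C.$$
The same holds if fixed skein elements are inserted between the factors.
\end{prop}
\begin{proof}
Up to a root of unity, $F_N(u)$ is the image of a product $\prod e^{Nu_ia_i}\in B_N$, where the $a_i$ are images of our letters by mapping classes. By Lemma \ref{norms} we may use $\|\cdot\|_{R_0}$. The supremum is attained at bounded $u$, so inserted elements can be moved to one end by Lemma \ref{egorov}.

We have $\iota(e^{Nua})=e^{u(N'a+\Theta_N-Da)}P$ with $\Theta_N\to\Theta(a)$. Duhamel's formula and Lemma \ref{egorov} give
$$\iota(F_N(u))=U_N\,F_{N+D}(u).$$
Here $U_N$ converges to a matrix $U$ of functions on $\boX$. It is $e^{-D\sum u_ia_i}$ times the backward parallel transport along the chain, composed with $P$.

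Let $\mathcal F(N)$ be the logarithm of the supremum, and suppose that $\mathcal F(N)-\varrho N$ is not bounded above. In some class mod $D$, choose a sequence of values of $N$ at which it exceeds all its earlier values. We may assume that the maximizers $u$ converge. Let $\nu_N$ be a functional of norm one with $\nu_N(F_N)=\|F_N\|$. Along an ultrafilter, $\nu(f)=\lim\nu_N(f_NF_N)/\|F_N\|$ defines a functional on holomorphic functions on $\boX$, with $\nu(1)=1$.

Replacing $u$ by $u+v/N$ gives $|\nu(fe^{\sum v_i(a_i-2\sK_i\bar u_i)})|\le\|f\|_{R_0}$, where each $a_i$ is evaluated at its place in the chain. By Liouville's theorem, $\nu$ kills the ideal of the critical equations.

Now apply $\iota$ entry by entry $k$ times to $F_{N-kD}(u)$. By \eqref{bounded} and the choice of $N$,
$$|\nu(w\,w'\,U^{(k)})|\le R_0^{{\rm length}(ww')}\big(Ce^{-D(\varrho+\mathcal Q(u))}\big)^k.$$
Here $w,w'$ are monomials in the central generators at the two ends of the chain, and $U^{(k)}$ is a product of $k$ entries of $U$. So $\nu$ is a nonzero bounded functional on a weighted $\ell^1$ algebra of commutative power series. It kills the relations among the variables and the critical equations, which therefore generate a proper closed ideal.

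A character of the quotient is a critical chain whose ends lie in a fixed compact set and for which $|U|\le Ce^{-D(\varrho+\mathcal Q)}$. On this chain $\sum u_ia_i=2\mathcal Q$. Lemma \ref{holonomy} gives $\varrho\le\mathcal Q+{\rm volume}/2\pi+C$.
\end{proof}

Fix from now on an ultrafilter on our sequence, and put ${\rm n}(\psi)=\lim\frac{2\pi}N\log\|\rho_N(\psi)\|$. Let $E_0$ be the slot of Lemma \ref{norms}, with $\sK=1$. Placed between two operators, it detects the product of their norms up to $e^{O(N)}$. Applying the proposition to $\rho_N(\psi^{-1})E_0\,\rho_N(\psi)$, we get
\begin{equation}\label{nv}
{\rm n}(\psi)\le{\rm v}(\psi)+C\le V_R(X,\psi X)+C'.
\end{equation}

\subsection{The lower bound}

\begin{prop}\label{lower}
There is $C$ such that ${\rm n}(\psi)\ge{\rm v}(\psi)-C$ for all $\psi$ in the level 4 congruence subgroup.
\end{prop}
\begin{proof}
Choose a very general complete intersection curve $\Hy^2/\Gamma$ in the moduli space of level 4. By Lefschetz's theorem, $\Gamma$ surjects onto the congruence subgroup. Let $\lambda_H$ and $\delta_H$ be the degrees of the Hodge bundle and of the boundary on this curve. Give the flat bundle $V_N$ a continuous metric for which the logarithm $\mathsf d_N(y,y')$ of the norm of parallel transport is $O(N(1+d(y,y')))$. This is possible since the cusps have multitwists as monodromy.

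\emph{A holomorphic section.} For coprime $2\le r'<r''$, the Virasoro minimal model has central charge $\mathsf c=1-6(r'-r'')^2/r'r''$ and weights
$$\Delta_{k',k''}=\frac{(k'r''-k''r')^2}{4r'r''}+\frac{\mathsf c-1}{24}.$$
Its coinvariants form a projectively flat bundle whose slope is $\mathsf c/2$ times the Hodge class \cite{DGT}. By \cite{DW}, the monodromy is the Reshetikhin--Turaev representation of its category of modules. This category has the fusion rules of SO(3) at an odd one of $r',r''$ times SU(2) at the other \cite{Wan}. The weights show that the two factors centralize each other, and identify them by \cite{FKe}. So the monodromy is $\rho_{r'/r''}\otimes\rho_{r''/r'}$, up to factors of finite image.

The vacuum vector is a holomorphic section. By the sewing theorem \cite{DGT}, its coordinates near a nodal curve are $O(\prod|\mathfrak q_e|^{\Delta_e})$ in the plumbing parameters, and they have exactly this order at a maximal degeneration.

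View this section as a map $\rho_{r''/r'}^*\to\rho_{r'/r''}$. If $r'$ is odd, take SO(3) on that side. The map is then generically injective: in the minor indexed by the same colourings on both sides, the diagonal term has strictly smallest order, by the Cauchy--Schwarz inequality. If $r'$ is even, we use $\Delta_{k',k''}=\Delta_{r'-k',r''-k''}$. The same minor appears among the composites with the operators which replace $k'$ by $r'-k'$ along a cycle. These operators lie in a finite group normalized by the mapping class group \cite{BHMV}, so we get an injection after tensoring the target with a representation of finite image.

Put $r_0=r$, $r_1=q$ mod $r$, and $r_{i+1}=-r_{i-1}$ mod $r_i$. After a bounded number of steps we reach $r_{k+1}=h$, with $r_k=r/t+O(1)$ and with bounded ratios $r_i/r_{i+1}$ for $i<k$. The model $(r_{k+1},r_k)$ has $\mathsf c=-6N+O(1)$, and the earlier ones have bounded $\mathsf c$. Apply the successive injections to its vacuum section. We get a nonzero holomorphic map $Y:\Hy^2\to V_N\otimes W$, where $W$ has bounded Lyapunov exponents. Moreover $\|Y\|e^\chi$ is bounded, for a function $\chi$ such that $dd^c\chi$ is invariant with total mass
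$$-\frac{\mathsf c}2\lambda_H+\frac{\mathsf c}{24}\delta_H+O(1)=\frac N4(12\lambda_H-\delta_H)+O(1).$$
Here $dd^c=\frac i\pi\partial\bar\partial$.

\emph{A random walk.} The function $V_R$ is Lipschitz on $\Hy^2\times\Hy^2$ and vanishes on the diagonal. In each variable $dd^cV_R$ is $1/2\pi$ times the Weil--Petersson form \cite{KrS}, so it has mass $\frac\pi2(12\lambda_H-\delta_H)$ \cite{Wol}.

Fix $o\in\Hy^2$ and a lift $\tilde\psi\in\Gamma$ of $\psi$. Let $(y_k)$ be the walk whose steps are uniform in balls of radius $d(o,\tilde\psi o)+2$. Modulo $\Gamma$ it is stationary, reversible and ergodic. The mean increment of a function with invariant $dd^c$ is proportional to its mass; call $\mathsf v$ that of $V_R(y,\cdot)$. The logarithm of the norm of $Y$ in a fixed fibre is subharmonic. Hence, as in \cite{EKMZ}, the top Lyapunov exponent of $V_N$ is at least the mean increment of $\chi$ minus $O(1)$, that is $N\mathsf v/2\pi-O(1)$.

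Mark independently with probability $\epsilon$ each step whose ends are within distance 1 of a translate of $(o,\tilde\psi o)$. Condition on $(y_0,y_1)$ being marked, and let $y_{-k}$ be the end of the previous marked step. Kac's formula and subadditivity give
$$\mathbb E\,V_R(y_{-k},y_1)=\mathsf v\,\mathbb E(k+1)\le\lim\frac{2\pi}N\,\mathbb E\,\mathsf d_N(y_{-k},y_1).$$
By dominated convergence and \eqref{nv}, the right side is at most $\mathbb E\,V_R(y_{-k},y_0)+{\rm n}(\psi)+C$.

Finally, $V_R(\cdot,y_1)-V_R(\cdot,y_0)$ is bounded and harmonic, so it is a convergent martingale along the reversed walk. As $\epsilon\to0$, its expectation at $y_{-k}$ tends to $\mathbb E\,V_R(y_0,y_1)$. Thus ${\rm n}(\psi)\ge V_R(o,\tilde\psi o)-C$, and Lemma \ref{natural} concludes.
\end{proof}

\section{Traces}

We now prove the main theorem. A power of $\phi$ is the product of a multitwist and of a commuting class which is pseudo-Anosov on each component of a subsurface $S$. The multitwist has image of finite order. So we assume that $\phi$ is the second factor, that it lies in the level 4 subgroup, and that $S\ne\emptyset$. Put $V=\vol(\phi)$.

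The character $x_\phi$ extends to a point of $\boX$, by gluing cusped Fuchsian representations of the other pieces. Lemma \ref{natural}, \eqref{nv} and Proposition \ref{lower} therefore give
\begin{equation}\label{growth}
{\rm n}(\phi^{\pm n})=nV+O(1).
\end{equation}
This proves the upper bound on the spectral radius. For the lower bound it suffices to find a large trace, since $\dim V_N=O(N^d)$. We write $X\lesssim Y$ for $X\le e^{o(N)}Y$ along the ultrafilter, uniformly in the other variables.

\subsection{An adapted norm}

Choose the letters for $S$ so that the central ones vanish at $x_\phi$, and arrange these in a slot $E$. Put $T=e^{-mNV/2\pi}\rho_N(\phi^m)$. Apply Propositions \ref{upper} and \ref{chains} to $\rho_N(\phi^{-nm})E_0\prod_j\rho_N(\phi^m)E(u_j)$, and use \eqref{growth} to remove the first factor. For each fixed $n$ we obtain
$$\Big\|\prod_{j=1}^nTE(u_j)\beta_j\Big\|\lesssim e^{CN+N\sK\sum|u_j|^2}\qquad(\beta_j\in\boB),$$
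with $C$ independent of $n$.

Let $n(N)\to\infty$ slowly. Following the construction of extremal norms by Rota and Strang, define $|v|$ as the supremum, over $n<n(N)$ and all $u_j,\beta_j$, of
$$\Big\|\prod_{j=1}^nTE(u_j)\beta_j\,v\Big\|\;e^{-N\sK\sum|u_j|^2-(C+1)Nn/n(N)}.$$
This norm is equivalent to the previous one up to $e^{O(N)}$, and $|TE(u)\beta|\lesssim e^{N\sK|u|^2}$. Cauchy's inequality with radius $\sqrt{k/N}$ bounds the ordered monomials of order $k$. Lemma \ref{words} then gives
\begin{equation}\label{local}
|Tw|\lesssim C_0^\ell\,(k/N)^{k/2}
\end{equation}
for words of order $k$ and length $\ell\le\epsilon_0N$.

By \eqref{growth}, we can choose a colouring of $\partial S$ for each $N$ so that $|T^n|\gtrsim1$ for all fixed $n$ on the corresponding space of $S$. We restrict to this space. Its dimension is $O(N^{d'})$, where $d'$ is the number of interior curves of a pants decomposition of $S$. We may replace $|\cdot|$ by a Hilbert norm, at a polynomial cost. The boundary curves are now scalars, and by \eqref{local} their limits lie over the parabolic values.

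\subsection{Weyl coordinates}

A \emph{series} is a formal sum of words in which those of order $k$ have length $O(k+1)$ and total coefficient $e^{O(k+1)}$. Give a word the weight $C_0^\ell\delta^k$. A series is \emph{null} if, for small $\delta$, its truncation at each order $n$ equals in the skein algebra a combination of words of length $O(n)$ and total weight $O(2^{-n})$. Null series form an ideal.

The character $x_\phi$ is discrete and faithful. So the interior pants curves are loxodromic and the pairs of pants are irreducible, which means that the finitely many values of $x$ over $x_\phi$ are off the walls. Each dual curve, or its square, acts by a three-term difference operator whose outer coefficients are quotients of wall factors \cite{MV}. As in Lemma \ref{coef}, the shifts by $\pm4t$ along an edge are therefore finite sums $\sum b_\mu f_\mu(x)$, with $f_\mu$ holomorphic near these values.

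Taylor expansion in the central elements of $\C[x]$ represents these shifts $Y_e^{\pm1}$, and the functions $\theta_e$, by series. The relations $[\theta_e,Y_{f}]=\frac4N\delta_{ef}Y_f$, $[Y_e,Y_f]=0$ and $Y_eY_e^{-1}=1$ hold modulo null series. Indeed, after truncation the error has coefficients $f_\mu$ which are geometrically small near these values. The pairs $(Y_e,\theta_eY_e^{-1})$ are Weyl pairs with central limits. After an affine symplectic change we get series $X_i,\Xi_i$, $i\le d'$, with
$$[\Xi_i,X_j]=\delta_{ij}/N,\qquad[X_i,X_j]=[\Xi_i,\Xi_j]=0.$$
Their limits vanish at $x_\phi$. By hyperbolicity we can arrange that $b\mapsto TbT^{-1}$ contracts the differentials of the $X_i$ on the leaf, and that its inverse contracts those of the $\Xi_i$.

Fix a small $\vartheta$, then a large $l$, and put $\sT=T^{l+1}$. For a polynomial $P$ in $X$ and $\Xi$, written with the $X$ on the left, let $[P]$ be its series truncated at order $\epsilon_1N$, with $\epsilon_1$ small. By \eqref{local}, the operator $\sT([P][P']-[PP'])\sT$ is exponentially small for monomials of degree at most $\epsilon_2N$, if $\epsilon_2\ll\epsilon_1$. The rate does not depend on $\epsilon_2$.

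We have $\sT X^\alpha\Xi^\beta\sT=TX'^\alpha T^{2l}\Xi'^\beta T$, where $X'=T^lXT^{-l}$ and $\Xi'=T^{-l}\Xi T^l$. Each of these series consists of a linear form in the central letters, which tends to 0 as $l$ grows, of terms of order at least 2, and of terms which are $o(1)$. Expand a product of $j$ of them and apply \eqref{local}, with $\delta=\sqrt{j/N}$. The words of order at most $4j$ contribute $(\vartheta\delta/2+C_l\delta^2+o(1))^j$, and the others $(C_l\delta^4)^j$. For $\epsilon_2$ small this gives
\begin{equation}\label{aniso}
|\sT[X^\alpha\Xi^\beta]\sT|\lesssim(\vartheta^2j/N)^{j/2},\qquad j=|\alpha|+|\beta|\le\epsilon_2N.
\end{equation}

\subsection{Reduction to bounded rank}

Let $k=\epsilon_2N/8$. Consider the truncated matrix units of the Fock module,
$$\sE_{\alpha\beta}=\frac{N^{(|\alpha|+|\beta|)/2}}{\sqrt{\alpha!\,\beta!}}\sum_{|\nu|\le k}\frac{(-N)^{|\nu|}}{\nu!}X^{\alpha+\nu}\Xi^{\beta+\nu},\qquad|\alpha|,|\beta|\le k.$$
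The relations $\sum\sE_{\alpha\alpha}=1$ and $\sE_{\alpha\mu}\sE_{\nu\beta}=\delta_{\mu\nu}\sE_{\alpha\beta}$ hold up to monomials of degree between $k$ and $8k$. If each variable has weight $\sqrt{k/N}$, these have total weight $e^{O(k)}$, with a constant depending only on $d'$. For small $\vartheta$, \eqref{aniso} shows that both relations hold between two factors $\sT$ up to $e^{-\eta N}$, for some $\eta>0$.

Let $\mathcal E$ be the block matrix $(\sT[\sE_{\alpha\beta}]\sT)_{\alpha,\beta}$, whose norm is $\lesssim1$. The direct sum of one copy of $\mathcal E$ for each index $\mu$ is exponentially close to the matrix $(\sT[\sE_{\alpha\mu}]\cdot[\sE_{\nu\beta}]\sT)$. The latter factors through our space, so it has rank $O(N^{d'})$. The number of copies is comparable to $N^{d'}$. Hence $\mathcal E$ is exponentially close to a matrix of bounded rank $R$.

We can thus write $\sT[\sE_{\alpha\beta}]\sT=\mathsf X_\alpha\mathsf Y_\beta$ through $\C^R$, up to an exponentially small error, with factors of norm $\lesssim1$. Then $\sT^2$ is close to $\sum\mathsf X_\alpha\mathsf Y_\alpha$. Since $|\sT^n|\gtrsim1$, the $R\times R$ matrices $\mathsf Y_\beta\mathsf X_\alpha$ have products of every fixed length with norm $\gtrsim1$.

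A product of sufficiently many $R\times R$ matrices is a universal combination of terms each containing the trace of a product of some of them \cite{Pro}. So some product of bounded length of the $\sT[\sE_{\alpha\beta}]\sT$ has trace $\gtrsim1$. Expand it in words. By \eqref{aniso} and \eqref{local}, the terms of degree or order at least $\epsilon N$ are exponentially small, for every $\epsilon$. Moving the factors $T$ together, we find a fixed positive multiple $n$ of $l+1$ and words $w$ of length $o(N)$ with $|\tr(T^nw)|\gtrsim1$.

\subsection{Removing the word}

Put $\mathsf t(b)=\tr(T^nb)$ and $\psi(b)=T^{-n}bT^n$, so that $\mathsf t(wb)=\mathsf t(\psi(b)w)$. Choose $C_1$ large, then $\delta$ small, then $\epsilon$ small. Among words of length $\ell\le\epsilon N$ and order $k$, take one which maximizes $|\mathsf t(w)|C_1^{-\ell}\delta^{-k}$. The maximum is $\gtrsim1$, so \eqref{local} forces $\ell<\epsilon N/2$.

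This word contains no central letter. Indeed, by hyperbolicity such a letter equals $b-\psi(b)$, for a combination $b$ of central letters, up to words of order at least 2 and terms $o(1)$. Commuting $b$ once around the trace multiplies the weighted value by at most $C(\delta+\ell/N\delta^2)+o(1)$, which is less than 1. The second rewriting rule shows likewise that the word has length at most 1.

Divide $\mathsf t$ by its maximum on $\boB$, which is thus $\gtrsim1$. As $\delta$ is arbitrary, the limit is a nonzero $\psi$-twisted trace on the quotient of the skein algebra of $S$ at $\tau_0$ by the central letters and the limiting boundary values. Since $x_\phi$ is a smooth point of its leaf, this quotient is a matrix algebra \cite{FKL2}. On it $\phi^m$ acts by conjugation by a fixed matrix $\mathsf g$, and the twisted trace is a multiple of $\tr(\mathsf g^n\,\cdot\,)$.

By the Skolem--Mahler--Lech theorem, we could choose $l$ so that $\tr\mathsf g^n\ne0$ for all positive multiples $n$ of $l+1$. Therefore $|\tr T^n|\gtrsim1$, and $T$ has spectral radius $\gtrsim1$. The ultrafilter was arbitrary, so the main theorem is proved.\qed

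\medskip
Two questions remain.
\begin{itemize}
\item[-] Is the dominant eigenvalue simple for $\tau=2/r$ and $\phi$ pseudo-Anosov on a closed surface? Our argument only produces a large trace for some bounded power of $\phi$. Ruling out cancellation in $\tr\rho_\tau(\phi)$ itself would give the Chen--Yang conjecture for closed fibred manifolds.
\item[-] Does Theorem \ref{level} hold for ${\rm SL}(n,\C)$? This seems to be the main obstacle to treating the conjecture for SU($n$) in the same way.
\end{itemize}

\end{document}
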